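\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The biharmonic two-obstacle problem]{The biharmonic two-obstacle problem in all dimensions and up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caffarelli, Friedman and Torelli proved in 1982 that solutions of the biharmonic two-obstacle problem are $C^{1,1}$ in dimensions two and three. We prove this optimal regularity in every dimension and for anisotropic bending energies. We also prove it up to a smooth clamped boundary, under the necessary condition that some admissible function is $C^{1,1}$. The obstacles may touch each other and the boundary data. For a convex lower and a concave upper obstacle we obtain a Hessian bound on arbitrary convex domains. The boundary results rest on a monotonicity formula.
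\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq2$ and let $\Omega\subset\R^n$ be a bounded domain. Given a load $f\in L^\infty(\Omega)$, boundary data $u_0$ and obstacles $\psi_1\leq\psi_2$, we consider the minimizer of
\begin{equation}\label{eq:E}
\mathcal E(v):=\int_\Omega\big[(Lv)^2-2fv\big]\dd x
\quad\text{in}\quad
\mathcal A:=\{v\in u_0+W^{2,2}_0(\Omega):\psi_1\leq v\leq\psi_2\}.
\end{equation}
Here $Lv:=A:D^2v+b\cdot\nabla v$, where $A$ and $b$ are smooth on $\overline\Omega$ and $A$ is symmetric and uniformly elliptic. This includes $L=\dv(A\nabla)$. For $L=\Delta$ and $n=2$, problem \eqref{eq:E} describes a clamped plate confined between two rigid surfaces.

For $L=\Delta$ and a single obstacle, the interior theory is classical. Frehse proved that the minimizer $u$ lies in $W^{3,2}_{loc}$ \cite{F71} and in $C^{1,1}_{loc}$ \cite{F73}. Caffarelli and Friedman \cite{CF} gave a potential theoretic proof of the latter result and showed $u\in C^2$ for $n=2$. These arguments use that the contact force $\Delta^2u-f$ is a nonnegative measure. We refer to \cite{DH} for a survey.

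With two obstacles the contact force has no sign. Caffarelli, Friedman and Torelli \cite{CFT} proved for $n=2,3$ that $u$ is still $C^{1,1}$, and that in general it is not $C^2$. Their restriction on the dimension comes from the embedding $W^{2,2}\hookrightarrow C^0$, which is needed to keep the two contact sets apart. Novaga and Okabe \cite{NO} discuss this point and work under the same restriction in the parabolic case. For $n\leq3$ there is also a bound on $Lu$ for the related optimal control problem with state constraints, due to Casas, Mateos and Vexler \cite{CMV}. To our knowledge, $C^{1,1}$-regularity has remained open for $n\geq4$.

A second question is what happens at $\partial\Omega$. For the second order obstacle problem, $C^{1,1}$-regularity up to the boundary goes back to Jensen \cite{J}. For plates one usually assumes that the obstacles stay strictly away from the boundary data, see \cite{CF,NO,BDS}. In low dimensions this removes all contact near $\partial\Omega$. The assumption excludes the simplest example, a loaded plate that is clamped to the table on which it rests ($u_0=\psi_1=0$). We know of no Hessian bound up to the boundary without such an assumption, even for one obstacle in the plane. This article answers both questions.

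\subsection{Main results}
We only need one-sided bounds on the second derivatives of the obstacles.

\begin{definition}\label{def:reg}
Real-valued obstacles $\psi_1\leq\psi_2$ are \emph{$K$-regular} on a set $D$ if for each $x\in D$ there are vectors $p_1,p_2$ with $|p_1|,|p_2|\leq K$ such that for all $y\in D$
\begin{align*}
\psi_1(y)&\geq\psi_1(x)+p_1\cdot(y-x)-K|y-x|^2,\\
\psi_2(y)&\leq\psi_2(x)+p_2\cdot(y-x)+K|y-x|^2.
\end{align*}
A function $u\in W^{2,2}(D)$ with $\psi_1\leq u\leq\psi_2$ is a \emph{solution in} the open set $D$ if
\begin{equation}\label{eq:VI}
\int_DLu\,L\varphi\dd x\geq\int_Df\varphi\dd x\qquad\text{for all }\varphi\in W^{2,2}_0(D)\text{ with }\psi_1\leq u+\varphi\leq\psi_2.
\end{equation}
\end{definition}

On a smooth domain, obstacles in $C^{1,1}(\overline\Omega)$ are $K$-regular for some $K$. The minimizer of \eqref{eq:E} is a solution in every open subset of $\Omega$. We write $\|v\|_D:=(|D|^{-1}\int_Dv^2)^{1/2}$, and $\|\cdot\|_\infty$ is the supremum norm on the set under consideration.

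\begin{theorem}[Interior regularity]\label{thm:int}
Let $n\geq2$, and let $u$ be a solution in a ball $B_r$, $r\leq1$, with $K$-regular obstacles. Then
\[
\|D^2u\|_{L^\infty(B_{r/8})}\leq C\big(r^{-2}\|u\|_{B_r}+\|Lu\|_{B_r}+r^2\|f\|_\infty+K\big),
\]
where $C$ depends only on $n$, the ellipticity constant and the $C^4$-norms of $A$ and $b$.
\end{theorem}

The starting point is an observation of \cite{CF}: $Lu$ is bounded below where $u=\psi_1$, and bounded above where $u=\psi_2$. This suggests that $(|Lu|-CK)_+$ is a subsolution of a second order equation. We prove this with a test function that does not require $u$ to be continuous. Harnack's inequality then turns the bound on $Lu$ into a bound on $D^2u$, as in the second order theory \cite{Caf}.

\begin{theorem}[Regularity up to the boundary]\label{thm:bdry}
Let $n\geq2$, let $\Omega$ be smooth, let $u_0\in C^4(\overline\Omega)$, and let the obstacles be $K$-regular on $\overline\Omega$. If $\mathcal A$ contains some $w\in C^{1,1}(\overline\Omega)$, then the minimizer $u$ lies in $C^{1,1}(\overline\Omega)$ and
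\[
\|u\|_{C^{1,1}(\overline\Omega)}\leq C(\Omega,L)\big(K+\|f\|_\infty+\|u_0\|_{C^4(\overline\Omega)}+\|w\|_{C^{1,1}(\overline\Omega)}\big).
\]
\end{theorem}

The existence of $w$ is clearly necessary. It holds whenever $\psi_1\leq u_0\leq\psi_2$, but it does not follow from $\mathcal A\neq\emptyset$, even for smooth data (Example \ref{ex:sharp}). By the examples in \cite{CFT}, one cannot replace $C^{1,1}$ by $C^2$.

For a special class of obstacles no smoothness of $\partial\Omega$ is needed. The next theorem covers constant obstacles on convex polytopes.

\begin{theorem}[Convex domains]\label{thm:cvx}
Let $n\geq2$, let $\Omega$ be convex, $L=\Delta$ and $u_0=0$. If $\psi_1\leq0$ is convex and $\psi_2\geq0$ is concave, then the minimizer satisfies
\[
\|D^2u\|_{L^\infty(\Omega)}\leq C(n)\,(\operatorname{diam}\Omega)^2\,\|f\|_\infty.
\]
\end{theorem}

Without obstacles, boundedness of the Hessian on convex domains is due to Mayboroda and Maz'ya \cite{MM}. We do not know whether it holds there for general $K$-regular obstacles. The estimates in Theorems \ref{thm:bdry} and \ref{thm:cvx} do not involve $\sup\psi_2$. Taking for $\psi_2$ a large constant, we see that both theorems also hold for a single obstacle.

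The boundary results use that the dilations $\lambda^{-2}u(\lambda x)$, $\lambda>1$, respect a convex lower and a concave upper obstacle. Testing with them leads to a weighted inequality in cylindrical coordinates. This method is taken from \cite{MM}, and the inequality is a relative of the monotonicity formula of Weiss \cite{W}; see \cite{DKV} for another fourth order variant. It yields Theorem \ref{thm:cvx} and a Liouville theorem in the half space.

General obstacles are not respected by dilations. Here we consider the first scale at which $u$ is large compared with $|x|^2$. By the Liouville theorem, $u$ is close to a large multiple of $x_n^2$ at this scale. This multiple lies between the obstacles, and we show that it can hardly change at smaller scales. A dichotomy of this kind was used for second order problems in \cite{ALS}.

Section \ref{sec:pre} contains preliminaries, and Section \ref{sec:int} proves Theorem \ref{thm:int}. In Section \ref{sec:mono} we derive the monotonicity formula, the Liouville theorem and Theorem \ref{thm:cvx}. Section \ref{sec:bdry} proves Theorem \ref{thm:bdry}.

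\section{Preliminaries about elliptic operators}\label{sec:pre}

We write $\R^n_+:=\{x_n>0\}$ and $B_r^+:=B_r(0)\cap\R^n_+$. A function in $W^{2,2}(B_r^+)$ is \emph{clamped} if its extension by zero lies in $W^{2,2}(B_r(0))$. The formal adjoint of $L$ is $L^*$. Unless stated otherwise, constants $C$ depend on the quantities listed in Theorem \ref{thm:int}, and radii are at most $1$.

\subsection{Linear estimates}
We use the following standard facts.
\begin{itemize}
\item[(E1)] On a bounded smooth domain $D$ one has $\|v\|_{W^{2,2}}\leq C(D,L)\|Lv\|_{L^2}$ for $v\in W^{2,2}_0(D)$ \cite[Lemma 9.17]{GT}. In particular, \eqref{eq:E} has a unique minimizer in the settings of Theorems \ref{thm:bdry} and \ref{thm:cvx}.
\item[(E2)] If $W\geq0$ and $\dv(A\nabla W+\beta W)\geq-m$ weakly in $B_{2\rho}$, with $\beta$ bounded and $m\geq0$ constant, then $\sup_{B_\rho}W\leq C(\|W\|_{B_{2\rho}}+m\rho^2)$. If $W\geq0$ and $|LW|\leq m$ in $B_{4\rho}$, then $\sup_{B_\rho}W\leq C(\inf_{B_\rho}W+m\rho^2)$ \cite[Theorems 8.17, 8.18]{GT}.
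\item[(E3)] If $|L^*Lv|\leq m$ in $B_\rho(x)$, then $|D^2v(x)|\leq C(\rho^{-2}\|v\|_{B_\rho(x)}+m\rho^2)$. If $V$ is clamped and biharmonic in $B^+_{1/8}$, then $\|V\|_{C^3(\overline{B^+_{1/16}})}\leq C(n)\|V\|_{W^{2,2}(B^+_{1/8})}$ \cite{ADN}.
\end{itemize}

\subsection{A Caccioppoli inequality}

\begin{lemma}\label{lem:cacc}
Let $D_r$ be a ball $B_r$ or the half ball $B_r^+$. Let $u$ be a solution in $D_r$, and let $w\in C^{1,1}(\overline{D_r})$ satisfy $\psi_1\leq w\leq\psi_2$. In the second case assume that $u$ and $w$ are clamped. Then
\[
\|D^2(u-w)\|_{D_{r/2}}\leq C\big(r^{-2}\|u-w\|_{D_r}+r^2\|f\|_\infty+\Theta\big)
\]
with $\Theta=\|Lw\|_\infty$. If $w$ is smooth, one may instead take $\Theta=r^2\|L^*Lw\|_\infty$.
\end{lemma}

\begin{proof}
By scaling assume $r=1$. Let $V:=u-w$, and let $\zeta\in C_0^\infty(B_1;[0,1])$ equal $1$ on $B_{1/2}$. The function $u-\zeta^4V$ lies between $u$ and $w$, so \eqref{eq:VI} gives
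\[
\int LV\,L(\zeta^4V)\leq\int f\zeta^4V-\int Lw\,L(\zeta^4V).
\]
Let $\alpha_2,\alpha_1,\alpha_0$ be the $L^2$-norms of $\zeta^2LV$, $\zeta\nabla V$ and $V$. Since $L(\zeta^4V)=\zeta^4LV+O(\zeta^3|\nabla V|+\zeta^2|V|)$, we find
\[
\alpha_2^2\leq C\alpha_2(\alpha_1+\alpha_0)+C(\|f\|_\infty+\Theta)(\alpha_2+\alpha_1+\alpha_0).
\]
Integrating $\zeta^2VLV$ by parts gives $\alpha_1^2\leq C\alpha_0(\alpha_2+\alpha_1+\alpha_0)$. Hence $\alpha_2+\alpha_1\leq C(\alpha_0+\|f\|_\infty+\Theta)$. This bounds $L(\zeta^2V)$ in $L^2$, and we conclude with the $W^{2,2}$-estimate for $\zeta^2V\in W^{2,2}_0(D_1)$.
\end{proof}

\section{Interior regularity}\label{sec:int}

\subsection{A bound for $Lu$}

\begin{prop}\label{prop:Lu}
In the setting of Theorem \ref{thm:int},
\[
\|Lu\|_{L^\infty(B_{r/2})}\leq C\big(\|Lu\|_{B_r}+r^2\|f\|_\infty+K\big).
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Reduction to smooth, separated obstacles.}
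Let $B:=B_{3r/4}$. Mollifying the obstacles and shifting them by small constants, we obtain smooth functions $\psi_1^\delta<\psi_1$ and $\psi_2^\delta>\psi_2$ on $\overline B$ that converge uniformly to $\psi_1,\psi_2$ as $\delta\to0$. They are again $K$-regular, as one sees by averaging the inequalities in Definition \ref{def:reg}.

Let $u^\delta$ minimize the energy on $B$ among all functions in $u+W^{2,2}_0(B)$ between $\psi_1^\delta$ and $\psi_2^\delta$. Since $u$ is a competitor, the energy of $u^\delta$ is at most that of $u$. By (E1) and strict convexity, $u^\delta\to u$ weakly in $W^{2,2}(B)$ and the energies converge. Thus $Lu^\delta\to Lu$ in $L^2(B)$, and it suffices to estimate $Lu^\delta$ on $B_{r/2}$ in terms of $\|Lu^\delta\|_B$.

We drop the index $\delta$. Now $u$ is bounded, and $u\in W^{3,2}_{loc}(B)$ by Lemma \ref{lem:H3}. Put $g:=Lu\in W^{1,2}_{loc}(B)$.

\textbf{Step 2.} \emph{An admissible test function.}
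Let $\sigma_1,\dots,\sigma_n$ be the columns of $A^{1/2}$, and set
\[
L_hv(x):=\frac1{h^2}\Big(\sum_{k=1}^n\big[v(x+h\sigma_k(x))+v(x-h\sigma_k(x))\big]+v(x+h^2b(x))-(2n+1)v(x)\Big).
\]
Taylor's formula with integral remainder and $u\in W^{3,2}_{loc}$ show that $L_hu\to g$ in $W^{1,2}_{loc}(B)$ as $h\to0$. By Definition \ref{def:reg} there is $M=CK$ with $L_h\psi_2\leq M$ for small $h$. Since $u\leq\psi_2$, we get
\begin{equation}\label{eq:room}
L_hu\leq M+(2n+1)h^{-2}(\psi_2-u).
\end{equation}
Let $G_j$ be smooth and nondecreasing, with $G_j=0$ on $(-\infty,M]$ and $G_j=1$ on $[M+\frac1j,\infty)$. Let $0\leq\zeta\in C_0^\infty(B)$. Locally $L_hu\in W^{2,2}\cap L^\infty\subset W^{1,4}$, so that
\[
\varphi:=\zeta\,G_j(L_hu)\in W^{2,2}_0(B).
\]
By \eqref{eq:room} we have $0\leq\varphi\leq C_{j,h,\zeta}(\psi_2-u)$. Hence a small positive multiple of $\varphi$ is admissible in \eqref{eq:VI}.

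\textbf{Step 3.} \emph{The subsolution.}
Let $\beta_i:=\sum_k\partial_kA_{ik}-b_i$. After one integration by parts, \eqref{eq:VI} reads
\[
\int A\nabla g\cdot\nabla\varphi\leq\int\big(\dv(\beta g)-f\big)\varphi.
\]
Letting $h\to0$, we may take $\varphi=\zeta G_j(g)$ here. We discard the nonnegative term $\zeta G_j'(g)A\nabla g\cdot\nabla g$ on the left and let $j\to\infty$. For $W:=(g-M)_+$ the result is
\[
\int A\nabla W\cdot\nabla\zeta\leq\int\big(\dv(\beta W)+M|\dv\beta|+|f|\big)\zeta.
\]
Now (E2) and a covering argument give the upper bound for $g$. For the lower bound, replace $(u,\psi_1,\psi_2,f)$ by $(-u,-\psi_2,-\psi_1,-f)$.
\end{proof}

\subsection{From $Lu$ to the full Hessian}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Let $\Sigma:=\|Lu\|_{L^\infty(B_{r/2})}+r^2\|f\|_\infty+K$. This is finite by Proposition \ref{prop:Lu}, so $u\in W^{2,q}_{loc}(B_{r/2})$ for all $q<\infty$. The contact set $\mathcal C:=\{u=\psi_1\}\cup\{u=\psi_2\}$ is therefore relatively closed in $B_{r/2}$, and $L^*Lu=f$ in $B_{r/2}\setminus\mathcal C$.

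Let $y\in\mathcal C\cap B_{r/4}$, say with $u(y)=\psi_1(y)$, and put $\ell_y(x):=\psi_1(y)+p_1\cdot(x-y)$. The function $W:=u-\ell_y+K|x-y|^2$ is nonnegative, vanishes at $y$, and satisfies $|LW|\leq C\Sigma$. By (E2),
\begin{equation}\label{eq:quad}
|u(x)-\ell_y(x)|\leq C\Sigma|x-y|^2\qquad\text{for }|x-y|\leq r/16.
\end{equation}
The case $u(y)=\psi_2(y)$ is symmetric. Since $u$ has a second order Taylor expansion almost everywhere, \eqref{eq:quad} gives $|D^2u|\leq C\Sigma$ almost everywhere on $\mathcal C\cap B_{r/8}$.

Now let $x\in B_{r/8}\setminus\mathcal C$ and $\rho:=\operatorname{dist}(x,\mathcal C)$. If $\rho<r/32$, choose $y\in\mathcal C$ with $|x-y|=\rho$. In $B_\rho(x)$ we have $L^*L(u-\ell_y)=f-L^*(b\cdot\nabla\ell_y)$. Then (E3) and \eqref{eq:quad} give $|D^2u(x)|\leq C\Sigma$. If $\rho\geq r/32$, we apply (E3) to $u$ in $B_{r/32}(x)$. Proposition \ref{prop:Lu} finishes the proof.
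\end{proof}

\begin{cor}\label{cor:int}
If in addition $\psi_1\leq w\leq\psi_2$ for some $w\in C^{1,1}(\overline{B_r})$, then
\[
\|D^2u\|_{L^\infty(B_{r/16})}\leq C\big(r^{-2}\|u\|_{B_r}+r^{-2}\|w\|_\infty+\|D^2w\|_\infty+r^2\|f\|_\infty+K\big).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:int} in $B_{r/2}$, and estimate $\|Lu\|_{B_{r/2}}$ by Lemma \ref{lem:cacc} and interpolation.
\end{proof}

\begin{remark}\label{rem:slope}
The bound on $p_i$ entered the estimates only through $b\cdot p_i$. For $L=\Delta$, $\psi_1$ convex and $\psi_2$ concave, the results of this section therefore hold with $K=0$.
\end{remark}

\section{A monotonicity formula}\label{sec:mono}

In this section $L=\Delta$, and constants depend only on $n$. We write $u_\lambda(x):=\lambda^{-2}u(\lambda x)$. Let $f\in L^\infty(\R^n)$, and let $u\in W^{2,2}_{loc}(\R^n)$ vanish on $\{x_n\leq0\}$. Our standing assumption is
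\begin{equation}\label{eq:dil}
\int\Delta u\,\Delta\Phi\geq\int f\Phi\qquad\text{for }\Phi=-\zeta u\ \text{ and for }\ \Phi=\zeta\,(u_\lambda-u),
\end{equation}
for all $\lambda>1$ and all radial $0\leq\zeta\in C^\infty_0(\R^n\setminus\{0\})$.

It will be verified through the following observation. Let $D$ be open and convex with $0\in\partial D$. Let $\psi_1\leq0$ be convex and $\psi_2\geq0$ concave on $D$. Then
\begin{equation}\label{eq:cone}
\psi_1(x)\leq\lambda^{-2}\psi_1(\lambda x),\qquad\lambda^{-2}\psi_2(\lambda x)\leq\psi_2(x)\qquad\text{if }\lambda x\in D,\ \lambda>1.
\end{equation}
Indeed, concavity and nonnegativity along the segment from $0$ to $\lambda x$ give $\psi_2(\lambda x)\leq\lambda\psi_2(x)$, and the same argument applies to $-\psi_1$.

\subsection{Cylindrical coordinates}
For $t\in\R$ and $\theta\in S^{n-1}$ let
\[
v(t,\theta):=e^{-2t}u(e^t\theta),\qquad F(t,\theta):=e^{2t}f(e^t\theta).
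\]
Primes denote $t$-derivatives, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ refer to $L^2(S^{n-1})$. Put $\Lambda:=-\Delta_{S^{n-1}}$ and $E:=\Lambda-n+2$. For $\Phi=e^{(2-n)t}\varphi$ one computes $\int f\Phi\dd x=\int\langle F,\varphi\rangle\dd t$ and
\[
\int\Delta u\,\Delta\Phi\dd x=\int\big\langle v''+(n+2)v'+2nv-\Lambda v,\ \varphi''-(n-2)\varphi'-\Lambda\varphi\big\rangle\dd t=:\mathcal B(v,\varphi).
\]
For smooth $v$ this equals $\int\langle\mathcal Pv,\varphi\rangle\dd t$, where
\begin{equation}\label{eq:P}
\mathcal Pv=v''''+2nv'''+(n^2-2E)v''-2nEv'+\Lambda(\Lambda-2n)v.
\end{equation}
We shall use the following functions of $t$:
\begin{gather*}
X:=\|v'\|^2,\qquad Q:=\|v''\|^2,\qquad R:=\langle Ev',v'\rangle,\qquad Y:=Q+R,\\
H:=\langle Ev,v\rangle,\qquad Z:=\|\Lambda v\|^2-2n\langle\Lambda v,v\rangle.
\end{gather*}

\begin{lemma}\label{lem:pos}
For almost every $t$ one has $X\leq R$, $\|v\|^2\leq H$ and $Z\geq0$. If $Z(t)=0$, then $v(t,\theta)=c\,(\theta_n)_+^2$ for some $c\in\R$. Moreover, for all $s\in\R$,
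\begin{equation}\label{eq:slab}
\int_s^{s+1}(Y+Z+H)\dd t\leq Ce^{-ns}\int_{\{e^s<|x|<e^{s+1}\}}|D^2u|^2\dd x.
\end{equation}
\end{lemma}

\begin{proof}
Both $v$ and $v'$ vanish on the lower hemisphere, and the first Dirichlet eigenvalue of a hemisphere is $n-1$. Hence $E\geq1$ on such functions, which gives the first two inequalities.

Let $\tilde v(\theta):=v(\theta)+v(-\theta)$. The two summands live on opposite hemispheres, so $Z(\tilde v)=2Z(v)$. The function $\tilde v$ contains only spherical harmonics of even degree $\ell$. On these, $\Lambda(\Lambda-2n)$ acts as multiplication by
\[
\ell(\ell-2)(\ell+n-2)(\ell+n)\geq0.
\]
Thus $Z\geq0$, and equality forces $\tilde v$ to be the restriction of a quadratic form. Since $v(t)\in W^{2,2}(S^{n-1})$, this form vanishes to first order on the equator. It is therefore a multiple of $\theta_n^2$.

By scaling it suffices to prove \eqref{eq:slab} for $s=0$. There it follows from Poincar\'e's inequality, as $u$ vanishes on half of the annulus.
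\end{proof}

\begin{lemma}\label{lem:two}
For all $0\leq\eta\in C_0^\infty(\R)$, with integrals taken over $t\in\R$,
\begin{equation}\label{eq:M1}
2n\int\eta Y+\frac12\int\eta'Z+\frac12\int(\eta'''-2n\eta''+n^2\eta')X
\leq\int\eta'\Big(\frac32Q+R\Big)+\int\eta\|F\|\sqrt Y
\end{equation}
and
\begin{equation}\label{eq:M2}
\int\eta Z+n\int\eta'H\leq n^2\int\eta Y+C\int(|\eta'|+|\eta''|)\big(Y+\sqrt{YH}\big)+\int\eta\|F\|\sqrt H.
\end{equation}
\end{lemma}

\begin{proof}
First let $v$ be any smooth function on the cylinder. Then $\langle v''',v'\rangle=\frac12X''-Q$ and $\langle v'''',v'\rangle=(\frac12X''-\frac32Q)'$. Integrating \eqref{eq:P} by parts, we obtain
\[
\mathcal B(v,\eta v')=-2n\int\eta Y+\int\eta'\Big(\frac32Q+R-\frac12Z\Big)-\frac12\int(\eta'''-2n\eta''+n^2\eta')X=:\mathcal I(v)
\]
and
\begin{align*}
\mathcal B(v,\eta v)={}&\int\eta\,(Z+Q+2R-n^2X)+n\int\eta'H+\int\eta''\langle v,v''\rangle\\
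&+\int\eta'\big(2\langle v',v''\rangle-2n\langle v,v''\rangle+nX+\langle(2E-n^2)v',v\rangle\big).
\end{align*}
The right hand sides are continuous quadratic forms on $W^{2,2}_{loc}$. In particular, the second identity holds for our function $v$. By \eqref{eq:dil} we have $\mathcal B(v,\eta v)\leq\int\eta\langle F,v\rangle$. Together with Lemma \ref{lem:pos} and $|\langle Ev',v\rangle|\leq\sqrt{RH}$, this gives \eqref{eq:M2}.

For \eqref{eq:M1} let $v_s:=(v(\cdot+s)-v)/s$ with $s>0$. Assumption \eqref{eq:dil} with $\lambda=e^s$ says that $\mathcal B(v,\eta v_s)\geq\int\eta\langle F,v_s\rangle$. With $P:=\partial_t^2-\Lambda$ we split
\[
\mathcal B(v,\eta v_s)=\int\eta\langle Pv,Pv_s\rangle+\mathcal R_s(v).
\]
In each term of $\mathcal R_s$, one of the two factors carries at most one derivative. Moving the difference quotient onto this factor shows that $\mathcal R_s(v)\to\mathcal R(v)$ as $s\to0$, where $\mathcal R$ is a continuous quadratic form on $W^{2,2}_{loc}$. For the first term we use $\alpha(\beta-\alpha)\leq\frac12(\beta^2-\alpha^2)$. We obtain
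\[
\limsup_{s\to0}\mathcal B(v,\eta v_s)\leq-\frac12\int\eta'\|Pv\|^2+\mathcal R(v).
\]
The right hand side equals $\mathcal I(v)$ for smooth $v$, and hence by density for all $v\in W^{2,2}_{loc}$. Thus $\mathcal I(v)\geq\int\eta\langle F,v'\rangle$, which implies \eqref{eq:M1}.
\end{proof}

Next we choose a weight for which all terms in \eqref{eq:M1} have a good sign. For $T\in\R$ consider the function that equals $(1+n(T-t))e^{n(t-T)}$ for $t\leq T$ and $1$ for $t\geq T$. Its derivative is $n^2(T-t)_+e^{n(t-T)}$, and $(\partial_t-n)^2$ maps this derivative to $n^2\delta_T$. Let $\eta_T$ be the convolution of this function with a fixed nonnegative mollifier supported in $[-1,1]$. Then
\begin{equation}\label{eq:eta}
0\leq\eta_T\leq1,\qquad0\leq\eta_T'\leq n\eta_T,\qquad\eta_T'''-2n\eta_T''+n^2\eta_T'\geq0.
\end{equation}
Moreover, $\eta_T=1$ on $[T+1,\infty)$ and $\eta_T'>0$ on $(-\infty,T-1)$.

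\begin{prop}\label{prop:mono}
For all $J\geq|T|+2$,
\[
\frac n4\int_{-\infty}^J\eta_TY+\frac12\int\eta_T'Z\leq C\int\|F\|^2+\frac CJ\int_J^{2J}(Y+Z).
\]
\end{prop}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For large $j\in\mathbb N$ we use \eqref{eq:M1} with
\[
\eta(t):=\eta_T(t)\,\chi(t+j)\,\chi(2-t/J).
\]
Consider first the terms in which no derivative falls on a cutoff. By \eqref{eq:eta}, the $X$-term is nonnegative and the first term on the right is at most $\frac{3n}2\int\eta Y$. The load term is at most $\frac n4\int\eta Y+C\int\|F\|^2$. This leaves $\frac n4\int\eta Y$ on the left.

Derivatives of $\chi(2-t/J)$ contribute at most $\frac CJ\int_J^{2J}(Y+Z)$. By \eqref{eq:slab}, derivatives of $\chi(t+j)$ contribute at most
\[
C_T\,je^{-nj}\int_{-j}^{1-j}(Y+Z)\leq C_T\,j\,m_j,\qquad m_j:=\int_{\{e^{-j}<|x|<e^{1-j}\}}|D^2u|^2.
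\]
Since $\sum_jm_j<\infty$, we have $\liminf_jjm_j=0$. Letting $j\to\infty$ along a suitable subsequence proves the claim.
\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{prop:liou}
Suppose that \eqref{eq:dil} holds with $f=0$ and that $\sup_{\rho\geq1}\|D^2u\|_{B_\rho(0)}<\infty$. Then $u=c\,(x_n)_+^2$ for some $c\in\R$.
\end{prop}

\begin{proof}
By \eqref{eq:slab}, $\int_s^{s+1}(Y+Z+H)$ is bounded for $s\geq0$. The right hand side in Proposition \ref{prop:mono} is therefore bounded in $J$, which gives $\int_0^\infty Y<\infty$.

Next we use \eqref{eq:M2} with $\eta(t)=\chi(t)\chi(J+1-t)$. All terms that involve $\eta'$ or $\eta''$ are bounded uniformly in $J$. Hence $\int_0^\infty Z<\infty$ as well.

Now the right hand side in Proposition \ref{prop:mono} tends to zero as $J\to\infty$. Taking $T=0$, we find $Y=0$ almost everywhere and $Z=0$ almost everywhere on $(-\infty,-1)$. So $v$ does not depend on $t$, and Lemma \ref{lem:pos} identifies it.
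\end{proof}

\subsection{Convex domains}

\begin{proof}[Proof of Theorem \ref{thm:cvx}]
By scaling and homogeneity assume $\operatorname{diam}\Omega=1$ and $\|f\|_\infty\leq1$. Fix $z\in\partial\Omega$, and choose coordinates with $z=0$ and $\Omega\subset\R^n_+$. Extend $u$ and $f$ by zero.

For $\lambda>1$ we have $\lambda^{-1}\Omega\subset\Omega$, so $u_\lambda\in W^{2,2}_0(\Omega)$. By \eqref{eq:cone}, $u_\lambda\in\mathcal A$. Since also $0\in\mathcal A$, small positive multiples of the functions $\Phi$ in \eqref{eq:dil} are admissible in \eqref{eq:VI}. Thus \eqref{eq:dil} holds.

Here $v=F=0$ for $t>0$, and $\|F(t)\|\leq Ce^{2t}$. Letting $T\to-\infty$ in Proposition \ref{prop:mono} gives $\int Y\leq C$. Consequently,
\[
\big|\sqrt{H(t)}-\sqrt{H(s)}\big|\leq\Big|\int_s^t\sqrt R\,\Big|\leq C|t-s|^{1/2}.
\]
As $H(0)=0$, it follows that $\int\|F\|\sqrt H\leq C$.

For $T\leq-1$ let $m:=\max_{[T,T+1]}\sqrt H$. We apply \eqref{eq:M2} with a weight that increases from $0$ to $1$ on $[T,T+1]$, namely $\chi(t-T)$ cut off for $t\geq1$. This yields $n(m-C)_+^2\leq C(1+m)$. Hence $H\leq C$ on $\R$, and so
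\[
\|u\|_{B_\rho(z)}\leq C\rho^2\qquad\text{for all }z\in\partial\Omega,\ \rho>0.
\]
For $x\in\Omega$ and $d:=\operatorname{dist}(x,\partial\Omega)$ we infer $\|u\|_{B_d(x)}\leq Cd^2$. Corollary \ref{cor:int} in $B_{d/2}(x)$, with $w=0$ and Remark \ref{rem:slope}, bounds $D^2u$ near $x$.
\end{proof}

\section{Analysis at the boundary}\label{sec:bdry}

Fix $\Gamma\geq1$. A clamped solution $u$ in $B_1^+$ is called \emph{normalized} if the following conditions hold.
\begin{itemize}
\item $A(0)=I$ and $A\geq\Gamma^{-1}I$, and the $C^4$-norms of $A$ and $b$ are at most $\Gamma$.
\item The obstacles are $\Gamma$-regular on $\overline{B_1^+}$, and $\|f\|_\infty,\|u\|_{B_1^+}\leq\Gamma$.
\item There is a clamped $w$ with $\psi_1\leq w\leq\psi_2$ and $\|D^2w\|_\infty\leq\Gamma$.
\end{itemize}
In this section constants depend on $n$ and $\Gamma$. Since $|w|\leq\Gamma x_n^2$, we have
\begin{equation}\label{eq:obs}
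\psi_1\leq\Gamma x_n^2,\qquad\psi_2\geq-\Gamma x_n^2,\qquad\psi_1+\Gamma|x|^2\text{ is convex},\qquad\psi_2-\Gamma|x|^2\text{ is concave}.
\end{equation}
Our goal is to bound $N(u,r):=r^{-2}\|u\|_{B_r^+}$.

\subsection{Blow-up at the first large scale}

\begin{lemma}\label{lem:blow}
Let $u^k$ be normalized solutions, and let $r_k\to0$. Suppose that $N(u^k,r_k)=k$ and that $N(u^k,r)\leq k$ for $r\in[r_k,1]$. Then a subsequence of $U_k(x):=u^k(r_kx)/(kr_k^2)$ converges in $L^2(B_1^+)$ to $cx_n^2$, for some $c\neq0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Compactness.}
We have $\|U_k\|_{B_\rho^+}\leq\rho^2$ for $1\leq\rho\leq1/r_k$. Lemma \ref{lem:cacc} gives $\|D^2U_k\|_{B^+_{\rho/2}}\leq C$ for these $\rho$. By Corollary \ref{cor:int}, the $U_k$ are also bounded in $C^{1,1}_{loc}(\R^n_+)$.

Extend $U_k$ by zero to $\{x_n\leq0\}$. A subsequence converges to some $U$, weakly in $W^{2,2}_{loc}(\R^n)$, strongly in $L^2_{loc}(\R^n)$, and locally uniformly in $\R^n_+$. The limit satisfies $\|U\|_{B_1^+}=1$ and the growth condition of Proposition \ref{prop:liou}. The rescaled operators converge to $\Delta$, and the rescaled loads converge to $0$.

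Let $\psi_{1,k},\psi_{2,k}$ be the obstacles, rescaled like $U_k$. They satisfy \eqref{eq:obs} with $\Gamma/k$ in place of $\Gamma$. Consider a sequence of concave functions that is locally uniformly bounded below on an open convex set. It has a subsequence that converges locally uniformly, either to a concave function or to $+\infty$. Hence we may assume $\psi_{i,k}\to\Psi_i$ locally uniformly in $\R^n_+$. Here $\Psi_1\leq0$ is convex or identically $-\infty$, and $\Psi_2\geq0$ is concave or identically $+\infty$. Also $\Psi_1\leq U\leq\Psi_2$.

\textbf{Step 2.} \emph{The limit problem.}
If $\Psi_i$ vanishes at one point of $\R^n_+$, then it vanishes identically. Since $U\neq0$, this cannot happen for both $i=1$ and $i=2$. Therefore $\Psi_1<\Psi_2$ everywhere, and the open sets $\{U<\Psi_2\}$ and $\{U>\Psi_1\}$ cover $\R^n_+$.

Let $0\leq\varphi\in C_0^\infty(\{U<\Psi_2\})$. A small positive multiple of $\varphi$ is an admissible perturbation of $U_k$ for all large $k$. Passing to the limit gives $\Delta^2U\geq0$ in $\{U<\Psi_2\}$. Likewise $\Delta^2U\leq0$ in $\{U>\Psi_1\}$. Thus $\mu:=\Delta^2U$ is a signed Radon measure on $\R^n_+$. It is nonnegative on $\{U=\Psi_1\}$, nonpositive on $\{U=\Psi_2\}$, and zero elsewhere.

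Let $\Phi\in W^{2,2}$ be continuous with compact support in $\R^n_+$, and suppose $\Psi_1\leq U+\Phi\leq\Psi_2$. By mollification,
\begin{equation}\label{eq:limVI}
\int\Delta U\,\Delta\Phi=\int\Phi\dd\mu\geq0.
\end{equation}

\textbf{Step 3.} \emph{Conclusion.}
By \eqref{eq:cone}, both $0$ and $\lambda^{-2}U(\lambda x)$ lie between $\Psi_1$ and $\Psi_2$. Let $\Phi$ be one of the functions in \eqref{eq:dil}, formed with $U$. Then \eqref{eq:limVI} applies to a small positive multiple of $\chi(x_n/\delta-1)\Phi$. As $\Phi$ is clamped, Hardy's inequality shows that $\chi(x_n/\delta-1)\Phi\to\Phi$ in $W^{2,2}$ as $\delta\to0$. So $U$ satisfies \eqref{eq:dil} with $f=0$, and Proposition \ref{prop:liou} applies. Finally, $c\neq0$ because $\|U\|_{B_1^+}=1$.
\end{proof}

\subsection{Improvement near a large multiple of $x_n^2$}
For $a\in\R$ define
\[
e(r,a):=r^{-2}\|u-ax_n^2\|_{B_r^+}+r|a|.
\]

\begin{lemma}\label{lem:flat}
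There are $\varepsilon,\vartheta\in(0,1)$ and $C_1\geq1$ with the following property. If $u$ is normalized, $|a|\geq1/\varepsilon$ and $e(r,a)\leq\varepsilon|a|$, then there is $a'\in\R$ with
\[
|a'-a|\leq C_1e(r,a)\qquad\text{and}\qquad e(\vartheta r,a')\leq\tfrac12e(r,a).
\]
\end{lemma}

\begin{proof}
The constants $C_1$ and $\vartheta$ are specified in Step 2 and depend only on $n$ and $\Gamma$. Suppose that the claim fails for $\varepsilon=1/k$, with data $u^k,r_k,a_k$ and $e_k:=e(r_k,a_k)$. Then $r_k\leq1/k$. By symmetry we may assume $a_k\geq k$.

\textbf{Step 1.} \emph{The function $a_kx_n^2$ lies between the obstacles.}
The functions $U_k(x):=u^k(r_kx)/(a_kr_k^2)$ converge to $x_n^2$ in $L^2(B_1^+)$. By Corollary \ref{cor:int} they also converge locally uniformly in the open half ball. The correspondingly rescaled obstacles $\psi_{i,k}$ satisfy \eqref{eq:obs} with $\gamma_k:=\Gamma/a_k\to0$ in place of $\Gamma$.

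Let $x=(x',x_n)\in B^+_{1/4}$. For large $k$, independently of $x$, we have
\[
\psi_{2,k}(x',\tfrac12)\geq U_k(x',\tfrac12)\geq\tfrac15\qquad\text{and}\qquad\psi_{2,k}(x',0)\geq0.
\]
Semiconcavity along the vertical segment gives $\psi_{2,k}(x)\geq\frac25x_n-\gamma_kx_n\geq\frac13x_n$. Hence
\begin{equation}\label{eq:gap}
\psi_{1,k}\leq\gamma_kx_n^2\qquad\text{and}\qquad\psi_{2,k}\geq x_n^2+\tfrac1{12}x_n\qquad\text{in }B^+_{1/4}.
\end{equation}
Thus $a_kx_n^2$ lies between the original obstacles in $B^+_{r_k/4}$. Moreover, on any fixed compact subset of $B^+_{1/4}$, the function $U_k$ touches neither obstacle for large $k$.

\textbf{Step 2.} \emph{Linearization.}
Let
\[
V_k(x):=\frac{r_k^{-2}u^k(r_kx)-a_kx_n^2}{e_k},\qquad\text{so that }\|V_k\|_{B_1^+}\leq1.
\]
Since $e_k\geq r_ka_k$, we have
\begin{equation}\label{eq:small}
r_k^2\big(\|f\|_\infty+\|L^*L(a_kx_n^2)\|_\infty\big)\leq Cr_ke_k.
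\end{equation}
By Step 1 we may apply Lemma \ref{lem:cacc} in $B^+_{r_k/4}$ with $w=a_kx_n^2$. This gives $\|V_k\|_{W^{2,2}(B^+_{1/8})}\leq C$. A subsequence converges to a clamped function $V$, weakly in $W^{2,2}(B^+_{1/8})$ and strongly in $L^2(B^+_{1/8})$. By the absence of contact and \eqref{eq:small}, $V$ is biharmonic.

The second order Taylor polynomial of a clamped $C^3$-function at $0$ is a multiple of $x_n^2$. So (E3) yields $C_1=C_1(n,\Gamma)\geq1$ and $|c|\leq C_1$ with
\[
|V-cx_n^2|\leq C_1|x|^3\qquad\text{in }B^+_{1/16}.
\]
Set $\vartheta:=1/(16C_1)$ and $a_k':=a_k+ce_k$. Then
\[
\frac{e(\vartheta r_k,a_k')}{e_k}\leq\vartheta^{-2}\|V_k-cx_n^2\|_{B_\vartheta^+}+\vartheta+\vartheta r_kC_1\leq\frac18+o(1).
\]
For large $k$ this contradicts the choice of the sequence.
\end{proof}

\subsection{Optimal regularity}

\begin{prop}\label{prop:growth}
Every normalized solution satisfies $N(u,r)\leq C$ for all $r\in(0,1]$.
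\end{prop}

\begin{proof}
Let $\varepsilon':=\min\{\varepsilon/2,1/(4C_1)\}$. We first claim that
\begin{equation}\label{eq:iter}
|a|\geq2/\varepsilon\ \text{ and }\ e(r,a)\leq\varepsilon'|a|\qquad\Longrightarrow\qquad N(u,\rho)\leq C|a|\ \text{ for all }\rho\leq r.
\end{equation}
Starting from $a_0=a$, Lemma \ref{lem:flat} inductively produces numbers $a_j$ with
\[
e(\vartheta^jr,a_j)\leq2^{-j}e(r,a)\qquad\text{and}\qquad|a_j-a|\leq2C_1e(r,a)\leq|a|/2.
\]
These bounds ensure that the hypotheses of the lemma persist at each step. They also give $N(u,\vartheta^jr)\leq2|a|$, and \eqref{eq:iter} follows.

Now suppose that there are normalized solutions $u^k$ with $\sup_rN(u^k,r)>k^2$. The function $N(u^k,\cdot)$ is continuous and at most $\Gamma r^{-2-n/2}$. For $k>\Gamma$ there is thus a largest radius $r_k$ with $N(u^k,r_k)=k$, and $r_k\to0$. By Lemma \ref{lem:blow}, $e(r_k,ck)=o(k)$ along a subsequence, with $c\neq0$.

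For large $k$, \eqref{eq:iter} then gives $N(u^k,\rho)\leq C|c|k$ for $\rho\leq r_k$. Since $N(u^k,\rho)\leq k$ for $\rho\geq r_k$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
We subtract $u_0$ from $u$, $w$ and the obstacles, and replace $f$ by $f-L^*Lu_0$. This reduces the problem to $u_0=0$. By homogeneity we may then assume $K+\|f\|_\infty+\|w\|_{C^{1,1}}\leq1$. From $\mathcal E(u)\leq\mathcal E(w)$ and (E1) we get $\|u\|_{W^{2,2}(\Omega)}\leq C$.

Fix $z\in\partial\Omega$, and flatten the boundary near $z$ by a smooth diffeomorphism that sends $z$ to $0$. The energy keeps its form, because the square root of the Jacobian can be absorbed into $A$ and $b$. The obstacles become $C$-regular. After a linear change of variables that preserves $\R^n_+$, and after multiplying the energy by a constant, we obtain a normalized solution. The constant $\Gamma$ depends only on $\Omega$ and $L$. Proposition \ref{prop:growth} yields
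\[
\|u\|_{\Omega\cap B_\rho(z)}\leq C\rho^2\qquad\text{for all }z\in\partial\Omega,\ \rho>0.
\]
Let $x\in\Omega$ and $\rho:=\min\{1,\operatorname{dist}(x,\partial\Omega)\}$. Then $\|u\|_{B_\rho(x)}+\|w\|_{L^\infty(B_\rho(x))}\leq C\rho^2$, and Corollary \ref{cor:int} bounds $D^2u$ near $x$. Hence $\|D^2u\|_{L^\infty(\Omega)}\leq C$, which proves the theorem.
\end{proof}

\begin{example}[The hypothesis on $w$ cannot be omitted]\label{ex:sharp}
Let $\Omega$ be smooth with $\Omega\cap B_1(0)=B_1^+$, and let $\zeta\in C_0^\infty(B_1(0);[0,1])$ equal $1$ near $0$. Take
\[
u_0=0,\qquad\psi_1=\zeta\,(x_1^2x_n-x_1^6),\qquad\psi_2=1.
\]
The function $v:=\zeta x_1^2x_n\,\chi(2x_n/x_1^4-1)$, set to zero on $\{x_1=0\}$, lies between the obstacles. It is $C^1$ on $\overline\Omega$ and vanishes on $\partial\Omega$ together with its gradient. Its Hessian is $O(x_1^{-2})$ on $\{x_1^4/2\leq x_n\leq x_1^4\}$ and bounded elsewhere, hence square integrable. Thus $v\in\mathcal A$.

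However, $\psi_1(s,0,\dots,0,2s^4)=s^6$ for small $s$, whereas a clamped $C^{1,\alpha}$-function is $O(s^{4+4\alpha})$ at this point. So the minimizer does not lie in $C^{1,\alpha}(\overline\Omega)$ for any $\alpha>\frac12$.
\end{example}

\appendix
\section{A technical fact}

The following is the two-obstacle version of the difference quotient argument in \cite{F71}. We use it only qualitatively.

\begin{lemma}\label{lem:H3}
Let $\psi_1<\psi_2$ be smooth on a closed ball $\overline B$, and let $u$ be a solution in $B$. Then $u\in W^{3,2}_{loc}(B)$.
\end{lemma}

\begin{proof}
Write $u=\psi_1+\omega U$ with $\omega:=\psi_2-\psi_1$, so that $0\leq U\leq1$. The operator $\tilde Lv:=L(\omega v)$ is elliptic with smooth coefficients, and $\tilde f:=\omega(f-L^*L\psi_1)$ is bounded. By \eqref{eq:VI},
\[
\int\tilde LU\,\tilde L\varphi\geq\int\tilde f\varphi\qquad\text{for all }\varphi\in W^{2,2}_0(B)\text{ with }0\leq U+\varphi\leq1.
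\]
Let $D_h^+$ and $D_h^-$ be the forward and backward difference quotients in a unit direction $\nu$. Let $\zeta\in C_0^\infty(B;[0,1])$ and $V:=D_h^+U$. For $\varphi:=\frac{h^2}2D_h^-(\zeta^2V)$, the value $(U+\varphi)(x)$ is a convex combination of $U(x)$ and $U(x\pm h\nu)$. So $\varphi$ is admissible for small $h$.

We move $D_h^-$ to the other factor. The commutators of $D_h^\pm$ with $\tilde L$ are bounded from $W^{2,2}$ to $L^2$, uniformly in $h$. Therefore
\[
\int\tilde LV\,\tilde L(\zeta^2V)\leq C\|\zeta V\|_{W^{2,2}},
\]
where $C$ now depends on all the data but not on $h$.

The function $V$ is bounded in $W^{1,2}$ near $\operatorname{spt}\zeta$, uniformly in $h$. Hence
\[
\zeta\tilde LV=\tilde L(\zeta V)+R_1,\qquad\tilde L(\zeta^2V)=\zeta\big(\tilde L(\zeta V)+R_2\big)+2\omega(A\nabla\zeta\cdot\nabla\zeta)V,
\]
with $R_1,R_2$ bounded in $L^2$. The integral of $\tilde LV$ against the last summand is bounded, by one integration by parts. We arrive at
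\[
\|\tilde L(\zeta V)\|_{L^2}^2\leq C\big(1+\|\zeta V\|_{W^{2,2}}\big).
\]
The $W^{2,2}$-estimate for $\tilde L$ now bounds $\zeta V$ in $W^{2,2}$, uniformly in $h$.
\end{proof}

\end{document}
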